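\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\bze}{\mathbf 0}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\CA}{\mathcal A}
\newcommand{\cm}{\mathsf m}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Metal--insulator transition for monotone potentials]
{Metal--insulator transition for bounded monotone quasiperiodic operators in dimensions three and higher}
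\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\ell^2(\Z^d)$, $d\ge 3$, with bounded monotone quasiperiodic potentials, such as the sawtooth $\{x+\bn\cdot\omega\}$. These operators are known to be uniformly localized when the hopping is small. We prove that, for almost every frequency and phase, large hopping produces transport which is ballistic up to a logarithmic factor at all large times. Consequently, every bounded Lipschitz monotone potential undergoes a transition in which all transport exponents change from $0$ to $1$. In the metallic regime we also construct an extended ground state. The delocalization results hold for all sampling functions of bounded variation. Their proof replaces the exclusion of resonances by a sum rule for truncations of the Aubry dual operator.
\end{abstract}
\maketitle

\section{Introduction}
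The subject of this paper is quantum transport for the family of operators on $\ell^2(\Z^d)$
\begin{equation}
\label{eq_h}
(H(x)\psi)_{\bn}=\ep(\Delta\psi)_{\bn}+f(x+\bn\cdot\omega)\psi_{\bn},\qquad (\Delta\psi)_{\bn}=\sum_{|\bm-\bn|_1=1}\psi_{\bm}.
\end{equation}
Here $\ep>0$ is the hopping strength, $\omega\in\R^d$ is the frequency vector, $x\in\T=\R/\Z$ is the phase, and $f$ is a real $1$-periodic function. We are mainly interested in bounded functions $f$ that are \emph{Lipschitz monotone}:
\begin{equation}
\label{eq_monotone}
f(y)-f(x)\ge y-x,\qquad 0\le x<y<1.
\end{equation}
Periodicity forces such a function to have a jump. The basic example is the sawtooth $f(x)=\{x\}$.

Monotone potentials localize very easily. For Diophantine frequencies, the Maryland model $f(x)=\tan\pi x$ has Anderson localization for every $\ep$ and in every dimension \cite{GFP,FP,Simon}. For $d=1$, Jitomirskaya and Kachkovskiy proved that localization at every $\ep$ and almost every phase persists for general Lipschitz monotone $f$, including the sawtooth \cite{JK1,Kach,JK2}. For $d>1$ and small $\ep$, localization was obtained by Bellissard, Lima and Scoppola \cite{BLS} for meromorphic $f$. Kachkovskiy, Parnovski and Shterenberg \cite{KPS1} derived it, for a wider class of unbounded potentials, from the convergence of the Rayleigh--Schr\"odinger series, and singled out $f(x)=\{x\}$ as a case requiring further analysis. That case was settled for small $\ep$ in \cite{CSZ,KPS2}. The recent work on spectral gaps \cite{KPS3,JS} also concerns either small $\ep$ or $d=1$. These results leave open whether, for $d>1$, the smallness of $\ep$ is a limitation of the methods or a feature of the sawtooth model.

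We show that for $d\ge3$ it is a feature of the model, and indeed of \emph{every} bounded monotone potential. For almost every frequency and all sufficiently large $\ep$, we prove the following (the precise statements are in the next section).
\begin{itemize}
\item For almost every phase and every large time $T$, a particle started at the origin is found at distance at least $T(\log T)^{-A}$ with probability at least $(\log T)^{-A}$. Together with \cite{CSZ,KPS2}, this gives a metal--insulator transition in the transport sense (cf.\ \cite{GK}); see Theorem \ref{th_transition}.
\item The ground state is extended, and the integrated density of states vanishes at the edge of the spectrum at the same rate as for the free Laplacian; see Theorem \ref{th_metal}. For $d\le 2$, the sawtooth has no such ground state at any $\ep$.
\end{itemize}

As far as we know, these are the first delocalization results for discontinuous potentials \eqref{eq_h} with $d>1$ and typical frequencies. Earlier work on extended states and ballistic transport for multi-dimensional quasiperiodic operators \cite{Bourgain,KLSS,KaPS,DGS}, and on quasiperiodic ground states \cite{Kozlov}, treats smooth, mostly analytic, potentials by perturbative constructions that avoid resonances. A jump obstructs this approach. The Aubry dual of \eqref{eq_h} then has hopping of order $1/|k|$ on $\Z$, which is the critical decay rate \cite{Levitov}. Heuristically, every dyadic scale makes the same proportion of quasimomenta resonant, so that excluding all resonances leaves nothing. The recent result on the Anderson model \cite{OAI} concerns independent random potentials and does not apply here.

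Our proof has two parts. In Section 3 we construct the ground state by playing the regularity of the heat flow in the phase against its regularity on the lattice. In Sections 4 and 5 we allow resonances to occur and estimate how much velocity they can destroy. The estimate comes from the convexity of sums of eigenvalues and is a version of the $f$-sum rule, familiar in physics from Kohn's discussion of the Drude weight \cite{Kohn}. It needs no transversality of eigenvalue branches. Near an extended ground state, the relative loss on each dyadic time scale is at most a positive power of the energy, up to logarithms, and this suffices to reach all times. The other tools are standard: the ground state transform, the heat kernel bounds of \cite{Delmotte}, the duality of \cite{GJLS}, and the current--current correlation measure (see, for example, \cite{BES}).

The transport that we exhibit is carried by energies within a negative power of $\log T$ from the edge of the spectrum. We do not determine the spectral type at large $\ep$, we do not claim that there is a single critical value of $\ep$, and we leave open the existence of a transition for $d=2$.

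\section{Transport moments and main results}
\subsection{The setting}
Let $\{e_{\bn}\}$ be the standard basis of $\ell^2(\Z^d)$. For $p>0$, define
$$
M_p(x,T)=\sum_{\bn\in\Z^d}|\bn|^p\,|\langle e_{\bn},e^{-iTH(x)}e_{\bze}\rangle|^2 .
$$
Conjugation by $e^{\pm n_j}$ changes $H(x)$ by a bounded operator. Hence $|\langle e_{\bn},e^{-iTH(x)}e_{\bze}\rangle|\le e^{C\ep T-|\bn|_\infty}$, which gives the ballistic upper bound
\begin{equation}
\label{eq_upper}
M_p(x,T)\le C(p,d)(1+\ep T)^p,\qquad T\ge0 .
\end{equation}
We write $N(E)$ for the integrated density of states and $\Var f$ for the total variation of $f$ over the circle, jumps included. A bounded function that is monotone on $[0,1)$ has $\Var f<\infty$.

The insulating regime is described by the following known result.
\begin{prop}[{\cite[Theorem 1.1 and Corollary 1.2]{KPS2}}; see also \cite{CSZ}]
\label{prop_kps}
Suppose that $f$ satisfies \eqref{eq_monotone} and that $\dist(\bn\cdot\omega,\Z)\ge c|\bn|^{-a}$ for some $a,c>0$ and all $\bn\ne\bze$. There is $\ep_0\in(0,1)$ such that, for $0<\ep<\ep_0$ and every $x$, the operator $H(x)$ has an orthonormal basis of eigenvectors $\psi[\bn]$, $\bn\in\Z^d$, with $|\psi[\bn]_{\bm}|\le\ep^{|\bm-\bn|_1/2}$.
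\end{prop}
In the metallic regime we use the \emph{simultaneous} Diophantine condition
\begin{equation}
\label{eq_dio}
\dist(k\omega,\Z^d)\ge\gamma|k|^{-1/s}\quad\text{for all }k\in\Z\setminus\{0\},\qquad\text{where }\gamma>0,\quad d-1<s<d.
\end{equation}
By the Borel--Cantelli lemma, for any such $s$ almost every $\omega$ satisfies \eqref{eq_dio} with some $\gamma$.

\subsection{Summary of the main results}
\begin{thm}
\label{th_transition}
Let $d\ge3$, and let $f$ be bounded and satisfy \eqref{eq_monotone}. There is $A=A(d)$ such that, for almost every $\omega\in\R^d$, there exist $0<\ep_0<\ep_1<\infty$ with the following properties.
\begin{enumerate}
\item If $0<\ep<\ep_0$, then $\sup_T M_p(x,T)<\infty$ for all $x$ and all $p>0$.
\item If $\ep>\ep_1$, then for almost every $x$, all $p>0$, and all $T>T_0(x,\ep,\omega,f)$,
$$
M_p(x,T)\ge\frac{T^p}{(\log T)^{A(p+1)}} .
$$
In particular, $\displaystyle\lim_{T\to+\infty}\frac{\log M_p(x,T)}{p\log T}=1$ for all $p>0$.
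\end{enumerate}
\end{thm}
Part (1) follows from Proposition \ref{prop_kps} by expanding $e_{\bze}$ in eigenvectors. Part (2) follows from \eqref{eq_upper} and the next theorem with $s=d-1/2$. This theorem does not use monotonicity. For instance, it also covers the Sturmian-type potentials, for which $f$ is the indicator function of an arc.

\begin{thm}
\label{th_metal}
Let $d\ge3$, and suppose that $\omega$ satisfies \eqref{eq_dio}. There exist $\la_0=\la_0(d,s,\gamma)>0$ and $A=A(d,s)$ such that the following holds whenever $\Var f\le\la_0\ep$.
\begin{enumerate}
\item There are $E_0\in\R$ and a real function $h\in L^\infty(\T)$ with $\|h-1\|_\infty\le 1/10$ such that, for almost every $x$, we have $E_0=\min\sigma(H(x))$ and the sequence $\psi_{\bn}=(-1)^{|\bn|_1}h(x+\bn\cdot\omega)$ solves $H(x)\psi=E_0\psi$. Moreover, for some $c,C>0$,
$$
cE^{d/2}\le N(E_0+\ep E)\le CE^{d/2},\qquad 0<E\le1 .
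$$
\item For almost every $x$ and all sufficiently large $T$,
\begin{equation}
\label{eq_main}
\sum_{|\bn|\ge T(\log T)^{-A}}|\langle e_{\bn},e^{-iTH(x)}e_{\bze}\rangle|^2\ge(\log T)^{-A}.
\end{equation}
\end{enumerate}
\end{thm}

Part (1) is proved in Section 3 and part (2) in Section 5. Section 6 contains two complementary results.
\begin{enumerate}
\item In any dimension and for \emph{any} frequency, transport is ballistic on average over the phase up to times of order $\ep^{-1}\exp\{c(\ep/\Var f)^{1/3}\}$ (Theorem \ref{th_long}). In particular, the one-dimensional localization of \cite{JK1} can set in only on exponentially large scales when $\ep$ is large.
\item The restriction $d\ge3$ in Theorem \ref{th_metal}(1) is sharp (Proposition \ref{prop_lowdim}).
\end{enumerate}

\section{The extended ground state}
\subsection{Normalization and the ground state transform}
We may assume that $f$ is not constant. Put $\la=\ep^{-1}\Var f$. After conjugating by $(-1)^{|\bn|_1}$, dividing by $\ep$, adding a constant and renaming $f$, the operator \eqref{eq_h} becomes
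\begin{equation}
\label{eq_normalized}
H(x)=H_0+\la f(x+\bn\cdot\omega),\qquad H_0=2d-\Delta,\qquad \int_{\T}f=0,\qquad \Var f=1 .
\end{equation}
In particular, $\|f\|_\infty\le1$. This transformation multiplies time by $\ep$ and does not otherwise change the probabilities in \eqref{eq_main}. We use the form \eqref{eq_normalized} in all proofs. In Sections 3 and 5 we assume $d\ge3$ and \eqref{eq_dio}, and $C,c$ denote positive constants that depend only on $d,s,\gamma$. Note that $s>2$.

If $h$ is a positive solution of $Hh=Eh$ on $\Z^d$, then for every sequence $u$
\begin{equation}
\label{eq_transform}
(H-E)(hu)=-h\,L_hu,\qquad (L_hu)_{\bn}:=h_{\bn}^{-1}\sum_{|\bm-\bn|_1=1}h_{\bm}(u_{\bm}-u_{\bn}).
\end{equation}
The operator $L_h$ generates the reversible random walk with conductances $h_{\bn}h_{\bm}$ and invariant measure $h_{\bn}^2$. We will use the discrete form of the estimates of Aronson and Nash.

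\begin{prop}[\cite{Delmotte}]
\label{prop_delmotte}
There exist $C,c>0$ and $\alpha\in(0,1)$, depending only on $d$, such that for every $h\colon\Z^d\to[1/2,3/2]$
\begin{align}
\label{eq_gauss}
0\le e^{tL_h}(\bn,\bm)&\le C(1+t)^{-d/2}\exp\big(-c|\bn-\bm|/\sqrt{1+t}\,\big),&&t\ge0,\\
\label{eq_holder}
|(e^{tL_h}u)_{\bn}-(e^{tL_h}u)_{\bm}|&\le C\big(|\bn-\bm|/\sqrt t\,\big)^{\alpha}\|u\|_\infty,&&t\ge1 .
\end{align}
\end{prop}
To match the setting of \cite{Delmotte}, add loops so that the total weight at $\bn$ equals $7d\,h_{\bn}^2$. The continuous-time walk considered there then has generator $L_h/(7d)$, and volume doubling and the Poincar\'e inequality hold with constants depending only on $d$. Estimate \eqref{eq_gauss} is a weakened form of the Gaussian upper bound, and \eqref{eq_holder} is the usual consequence of the parabolic Harnack inequality.

\subsection{Periodic approximations}
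By Dirichlet's theorem and \eqref{eq_dio}, there are infinitely many $q$ such that $\dist(q\omega,\Z^d)<\dist(k\omega,\Z^d)$ for all $0<k<q$. For such $q$, let $\omega'$ be a point of $q^{-1}\Z^d$ nearest to $\omega$. For $0<|k|\le q/2$ we have $|k\omega-k\omega'|\le\frac12\dist(k\omega,\Z^d)$. Reducing $k$ modulo $q$, we obtain
\begin{equation}
\label{eq_dio_q}
\dist(k\omega',\Z^d)\ge\tfrac12\gamma|k|^{-1/s}\quad\text{for all }k\notin q\Z .
\end{equation}
In particular, the components of $\omega'$ generate the group $\Z_q:=q^{-1}\Z/\Z$. We identify a function $g$ on $\Z_q$ with the step function on $\T$ that is constant on each interval $[j/q,(j+1)/q)$, and write $\osc g=\max g-\min g$.

\begin{lem}
\label{lem_osc}
Let $g\colon\Z_q\to\R$ satisfy $|g(x+\bn\cdot\omega')-g(x)|\le\varkappa|\bn|^\alpha$ for all $x\in\Z_q$, $\bn\in\Z^d$. Then, for every $R\ge1$,
$$
\osc g\le C\big(\varkappa R^\alpha+R^{-s}\Var g\big).
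$$
\end{lem}
\begin{proof}
Fix a Schwartz function $w\ge0$ on $\R^d$ with integral one, whose Fourier transform is supported in the open unit ball. By Poisson summation, $w_R(\bn)=R^{-d}w(\bn/R)$ is a probability distribution on $\Z^d$, and $\sum_{\bn}w_R(\bn)e^{2\pi i\bn\cdot\theta}=0$ whenever $\dist(\theta,\Z^d)\ge1/R$.

Let $\eta$ be the law on $\T$ of $\bn\cdot\omega'+y$, where $\bn$ has distribution $w_R$ and $y$ is independent and uniform on $[0,1/q)$. The $k$-th Fourier coefficient of $\eta$ vanishes for $0<|k|\le(\gamma R/2)^s$. For $k\in q\Z$ this is due to $y$, and otherwise it follows from \eqref{eq_dio_q}. By the Erd\H{o}s--Tur\'an inequality, $|\eta(I)-|I||\le CR^{-s}$ for every arc $I$. Koksma's inequality (see \cite[Chapter 2]{KN} for both) now gives, for $x\in\Z_q$,
$$
\Big|\sum_{\bn}w_R(\bn)g(x+\bn\cdot\omega')-\int_{\T}g\Big|=\Big|\int_{\T}g(x+y)\,d\eta(y)-\int_{\T}g\Big|\le CR^{-s}\Var g .
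$$
The sum on the left differs from $g(x)$ by at most $C\varkappa R^\alpha$.
\end{proof}

\subsection{Construction of the ground state}
\begin{thm}
\label{th_ground}
There is $\la_0=\la_0(d,s,\gamma)\in(0,1)$ such that, for $0\le\la\le\la_0$, one can find $E_0\in\R$ and a real $h\in L^\infty(\T)$ with $\|h-1\|_\infty\le1/10$ and
\begin{equation}
\label{eq_ground}
\sum_{j=1}^d\big(2h(x)-h(x+\omega_j)-h(x-\omega_j)\big)+\la f(x)h(x)=E_0h(x)\quad\text{for a.e. }x .
\end{equation}
\end{thm}
\begin{proof}
Let $q,\omega'$ be as above, and let $f_q$ be the step function obtained by averaging $f$ over the intervals $[j/q,(j+1)/q)$. Then $\Var f_q\le1$ and $\|f_q\|_\infty\le1$. Denote by $H_q$ the operator on $\ell^2(\Z_q)$ given by the left hand side of \eqref{eq_ground}, with $\omega,f$ replaced by $\omega',f_q$. By the Perron--Frobenius theorem, its lowest eigenvalue $E_q\in[-\la,\la]$ is simple and has a positive eigenvector $h_q$, which we normalize by $\int_{\T}h_q=1$. The vector $h_q$ depends continuously on $\la$ and equals $1$ at $\la=0$. We claim that, for $\la\le\la_0$ with $\la_0$ independent of $q$,
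\begin{equation}
\label{eq_bootstrap}
\|h_q-1\|_\infty\le1/2\quad\text{implies}\quad\|h_q-1\|_\infty\le1/10 .
\end{equation}

Assume the first inequality. Let $Q_t=e^{-t(H_q-E_q)}$ and $z_t=Q_t1$. Since $Q_t$ preserves positivity and fixes $h_q$, we have $1/3\le z_t\le3$. Hence $Q_t$ has norm at most $3$ on $\ell^\infty(\Z_q)$ and, being symmetric, also on $\ell^1(\Z_q)$.

\emph{Regularity in the phase.} The shift $S$ by $1/q$ commutes with the kinetic part of $H_q$. By Duhamel's formula,
$$
Sz_t-z_t=-\la\int_0^tQ_{t-r}\big[(Sf_q-f_q)\,Sz_r\big]\,dr .
$$
Taking $\ell^1$ norms, we get $\Var z_t\le9\la t$. Therefore, the function
$$
g_t:=\log z_{2t}-\log z_t
$$
satisfies $\Var g_t\le Ct$.

\emph{Regularity on the lattice.} Fix $x\in\Z_q$ and lift all functions to $\Z^d$ through $\bn\mapsto x+\bn\cdot\omega'$. By \eqref{eq_transform}, the lift of $u_t:=z_t/h_q$ equals $e^{tL_{h_q}}(1/h_q)$, and it takes values in $[2/3,2]$. Since $g_t=\log u_{2t}-\log u_t$, estimate \eqref{eq_holder} gives
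$$
|g_t(x+\bn\cdot\omega')-g_t(x)|\le Ct^{-\alpha/2}|\bn|^\alpha,\qquad t\ge1 .
$$

Because $s>2$, we can fix $\beta\in(1/s,1/2)$. Lemma \ref{lem_osc} with $R=t^\beta$ yields
$$
\osc g_t\le C\big(t^{-\alpha(1/2-\beta)}+t^{1-\beta s}\big)\le Ct^{-c}.
$$
As $t\to\infty$, the function $z_t$ converges to a positive multiple of $h_q$. Also, $e^{-2\la t}\le z_t\le e^{2\la t}$, since $|\la f_q-E_q|\le2\la$. Thus, for any $t_1\ge1$,
$$
\osc\log h_q\le\osc\log z_{t_1}+\sum_{j\ge0}\osc g_{2^jt_1}\le4\la t_1+Ct_1^{-c}.
$$
Choose $t_1$ large and then $\la_0$ small, so that the right hand side is at most $\log(11/10)$. Since $h_q$ has mean one, this proves \eqref{eq_bootstrap}. By continuity in $\la$, we have $\|h_q-1\|_\infty\le1/10$ for all $\la\le\la_0$.

Finally, let $q\to\infty$ along a subsequence on which $E_q\to E_0$ and $h_q\to h$ in the weak$^*$ topology of $L^\infty(\T)$. We have $\omega'\to\omega$ and $f_q\to f$ in $L^1(\T)$. Testing the equation $H_qh_q=E_qh_q$ against smooth functions, we obtain \eqref{eq_ground}.
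\end{proof}

\begin{rem}
Up to time $t$, the heat flow distinguishes phases at distance about $1/t$, and it averages over a lattice ball of radius about $\sqrt t$. The phases in that ball are equidistributed down to the scale $t^{-s/2}$. The second scale is finer than the first when $s>2$, which is compatible with \eqref{eq_dio} precisely for $d\ge3$.
\end{rem}

\subsection{The heat kernel and the density of states}
In the rest of this section and in Section 5, we assume $\la\le\la_0$ and subtract $E_0$ from $H$. For almost every $x$, the sequence $h_{\bn}=h(x+\bn\cdot\omega)$ then solves $H(x)h=0$. By \eqref{eq_transform}, we have $H(x)\ge0$ and
$$
P_t:=e^{-tH(x)}=h\,e^{tL_h}h^{-1}.
$$
Thus the matrix elements of $P_t$ satisfy \eqref{eq_gauss}. Let $X$ be the operator of multiplication by $n_1$. Summing \eqref{eq_gauss}, we obtain, uniformly for almost every $x$,
\begin{equation}
\label{eq_heat_upper}
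\|X^aP_te_{\bze}\|^2\le C(1+t)^{a-d/2}\quad(a=0,1,2),\qquad\|[X,P_t]\|\le C(1+t)^{1/2}.
\end{equation}

\begin{lem}
\label{lem_heat_lower}
For almost every $x$, all $t\ge C$, and $a=0,1$, we have $\|X^aP_te_{\bze}\|^2\ge ct^{a-d/2}$.
\end{lem}
\begin{proof}
The identity $P_th=h$ implies $\sum_{\bn}P_t(\bn,\bze)\ge9/11$. By \eqref{eq_gauss}, if $\Lambda$ is a large constant and $t$ is large, each of the regions $|\bn|>\Lambda\sqrt t$ and $|n_1|<\sqrt t/\Lambda$ contributes at most $1/4$ to this sum. The remaining region has at most $Ct^{d/2}$ points and contributes at least $1/4$. Apply the Cauchy--Schwarz inequality on that region.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th_metal}(1)$]
It remains to estimate $N$. By \eqref{eq_heat_upper} and Lemma \ref{lem_heat_lower}, the Laplace transform
$$
\ell(t):=\int e^{-tE}dN(E)=\int_{\T}\|P_{t/2}e_{\bze}\|^2dx
$$
is comparable to $t^{-d/2}$ for $t\ge1$. We have $N(E)\le e\,\ell(1/E)$ and $N(\Lambda/t)\ge\ell(t)-e^{-\Lambda/2}\ell(t/2)$. With $\Lambda$ a large constant, these inequalities give the two bounds on $N$. In particular, $0$ belongs to the support of $dN$, which is the almost sure spectrum.
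\end{proof}

\section{A sum rule for the dual operator}
The results of this section hold for the operator \eqref{eq_normalized}, possibly shifted by a constant, with arbitrary $d$, $\omega$ and $\la$.

\subsection{Covariant operators and duality}
Let $\CA$ be the set of operator families on $\ell^2(\Z^d)$ of the form $Y(x)_{\bn\bm}=y_{\bm-\bn}(x+\bn\cdot\omega)$, where $\|y_{\bn}\|_{L^\infty(\T)}$ decays faster than any exponential. It is a $*$-algebra containing $H$, and it is closed under entire functions and under $Y\mapsto[X,Y]$. The formula $\tau(Y)=\int_{\T}y_{\bze}(x)\,dx$ defines a trace on $\CA$. We put
$$
\|Y\|_\tau^2=\tau(Y^*Y)=\int_{\T}\|Y(x)e_{\bze}\|^2dx .
$$
Left and right multiplication by $H$ are commuting bounded self-adjoint operators on the completion of $\CA$ in this norm. Both are non-negative if $H\ge0$. Let $\cm(dE,dE')$ be their joint spectral measure associated with the velocity
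$$
B=i[H,X]=B^*.
$$
The measure $\cm$ has total mass $\|B\|_\tau^2=2$. It is symmetric in $(E,E')$, since $Y\mapsto Y^*$ fixes $B$ and interchanges the two multiplications. For an entire function $F$, put
$$
F^{[1]}(E,E')=\frac{F(E)-F(E')}{E-E'} .
$$
Expanding $F$ in a power series, we see that $[X,F(H)]$ is obtained by applying the function $iF^{[1]}$ of the two multiplication operators to $B$. Hence, for entire $F,F_1,F_2$,
\begin{equation}
\label{eq_calculus}
\tau\big([X,F(H)]^*F_1(H)[X,F(H)]F_2(H)\big)=\int|F^{[1]}(E,E')|^2F_1(E)F_2(E')\,d\cm .
\end{equation}

The \emph{dual} of $Y\in\CA$ is the family of operators on $L^2(\T)$
$$
(\widehat Y(\theta)u)(x)=\sum_{\bn}e^{2\pi i\bn\cdot\theta}y_{\bn}(x)u(x+\bn\cdot\omega),\qquad\theta\in\T^d .
$$
It is analytic in $\theta$, and $Y\mapsto\widehat Y(\theta)$ is a $*$-homomorphism that respects entire functions. Let $\chi_k(x)=e^{2\pi ikx}$ and $\partial=(2\pi)^{-1}\partial/\partial\theta_1$. The dual of $-i[X,Y]$ is $\partial\widehat Y$. Integrating over $\theta$, we get, for all $k\in\Z$ and $u\in L^2(\T)$,
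\begin{equation}
\label{eq_dual}
\int_{\T^d}\langle\chi_k,\widehat Y(\theta)\chi_k\rangle\,d\theta=\tau(Y),\qquad
\int_{\T^d}\|\widehat Y(\theta)u\|^2d\theta\le\|u\|^2\sum_{\bn}\|y_{\bn}\|_\infty^2 .
\end{equation}
The dual of the potential is multiplication by $\la f$, and the dual of $H_0$ is diagonal:
$$
\widehat H_0(\theta)\chi_k=W(\theta+k\omega)\chi_k,\qquad W(\theta)=4\sum_{j=1}^d\sin^2\pi\theta_j\ge16\dist(\theta,\Z^d)^2 .
$$

\subsection{Truncation}
Let $\Pi=\Pi_K$ be the orthogonal projection onto the span of $\chi_0,\ldots,\chi_{K-1}$, and let $\Pi^\perp=1-\Pi$. We denote the trace norm by $\|\cdot\|_1$ and the Hilbert--Schmidt norm by $\|\cdot\|_{\HS}$.

\begin{lem}
\label{lem_hankel}
We have $\|[\Pi,\widehat H(\theta)]\|_1=\la\|[\Pi,f]\|_1\le C\la\log2K$, with an absolute constant $C$.
\end{lem}
\begin{proof}
It suffices to estimate $\Pi^\perp f\Pi$. Its matrix elements are
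$$
\frac1{2\pi i(k-l)}\int_{\T}e^{-2\pi i(k-l)y}\,df(y),\qquad0\le l<K,\quad k\notin[0,K).
$$
For fixed $y$, the exponential factor amounts to conjugation by a diagonal unitary operator. Since $\Var f=1$, it remains to estimate the matrix $(k-l)^{-1}$. Up to signs and relabeling, it consists of two copies of the matrix
$$
\frac1{a+b+1}=\int_0^1u^au^b\,du,\qquad a\ge0,\quad0\le b<K.
$$
The integrand has rank one, so the trace norm of this matrix does not exceed
$$
\int_0^1(1-u^2)^{-1/2}\min\{K,(1-u^2)^{-1}\}^{1/2}\,du\le C\log2K.\qedhere
$$
\end{proof}

Fix an entire function $F$ which is real on $\R$, and let $G=F(H)$. Denote by $\mu$ the image of the measure $|F^{[1]}|^2d\cm$ under the map $(E,E')\mapsto(g,g')=(F(E),F(E'))$. Let $G_K(\theta)$ be the $K\times K$ matrix $\Pi\widehat G(\theta)\Pi$, and let $Q_g=Q_g(\theta)$ be its eigenprojections, labeled by the distinct eigenvalues $g$. The finite-dimensional counterpart of $\mu$ is
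$$
\mu_K=\frac1K\int_{\T^d}\sum_{g,g'}\|Q_g(\partial G_K)Q_{g'}\|_{\HS}^2\,\delta_{(g,g')}\,d\theta .
$$
With $v=\sup_\theta\|\partial\widehat G(\theta)\|$, the truncation error will be measured by
\begin{equation}
\label{eq_bk}
b_K=\frac1K\int_{\T^d}\Big(v^2\|[\Pi,\widehat G]\|_1+v\|[\Pi,\partial\widehat G]\|_1\Big)d\theta .
\end{equation}

\begin{lem}
\label{lem_truncation}
For all $y,y'\in\R$,
$$
\Big|\int e^{i(yg+y'g')}\,d(\mu-\mu_K)\Big|\le2(1+|y|+|y'|)\,b_K .
$$
\end{lem}
\begin{proof}
For an operator $Y$ on $L^2(\T)$, let $Y^\circ=\Pi Y\Pi+\Pi^\perp Y\Pi^\perp$. Then $\|Y^\circ\|\le\|Y\|$ and $Y-Y^\circ=(2\Pi-1)[\Pi,Y]$. Put
$$
Y_1=(\partial\widehat G)e^{iy\widehat G}(\partial\widehat G)e^{iy'\widehat G},\qquad
Y_2=(\partial\widehat G)^\circ e^{iy\widehat G^\circ}(\partial\widehat G)^\circ e^{iy'\widehat G^\circ}.
$$
By \eqref{eq_calculus} and \eqref{eq_dual}, the integral against $\mu$ equals $K^{-1}\int\tr(\Pi Y_1)\,d\theta$. By definition, the integral against $\mu_K$ equals $K^{-1}\int\tr(\Pi Y_2)\,d\theta$. Duhamel's formula gives $\|e^{iy\widehat G}-e^{iy\widehat G^\circ}\|_1\le|y|\,\|[\Pi,\widehat G]\|_1$. Replacing the four factors one at a time, we obtain
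$$
\|Y_1-Y_2\|_1\le2v\|[\Pi,\partial\widehat G]\|_1+(|y|+|y'|)v^2\|[\Pi,\widehat G]\|_1 .\qedhere
$$
\end{proof}

\subsection{The sum rule}
The next lemma is our substitute for the analysis of resonances.
\begin{lem}
\label{lem_sum_rule}
Let $\kappa\in[-\infty,\infty)$ and let $J\ge1$ be an integer. Suppose that, for every $\theta$, at most $J$ eigenvalues of $G_K(\theta)$, counted with multiplicity, exceed $\kappa$. Then
$$
\int_{\{g,g'>\kappa,\ g\ne g'\}}\frac{d\mu_K}{|g-g'|}\le(J-1)\,a_K,\qquad\text{where}\quad a_K:=\frac1K\int_{\T^d}\|\partial^2G_K\|_1\,d\theta .
$$
\end{lem}
\begin{proof}
We may assume $J\le K$. Fix $\theta_2,\ldots,\theta_d$. By Rellich's theorem \cite[Section II.6]{Kato}, the eigenvalues and orthonormal eigenvectors of $G_K$ can be chosen analytic in $\theta_1\in\R$. Outside a discrete set of $\theta_1$, the order of these branches is locally constant. There we label them as $g_1\ge\dots\ge g_K$, with eigenvectors $u_1,\ldots,u_K$. Second order perturbation theory gives, for $\Sigma_j=g_1+\dots+g_j$,
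\begin{equation}
\label{eq_second}
\partial^2\Sigma_j=\sum_{i\le j}\langle u_i,(\partial^2G_K)u_i\rangle+2\sum_{\substack{i\le j<l\\ g_i\ne g_l}}\frac{|\langle u_l,(\partial G_K)u_i\rangle|^2}{g_i-g_l}.
\end{equation}
Here the terms with $i,l\le j$ have cancelled in pairs. Identically equal branches do not contribute, because $\langle u_l,(\partial G_K)u_i\rangle=(g_i-g_l)\langle u_l,\partial u_i\rangle$ for $i\ne l$.

The function $\Sigma_j$ is periodic and is the maximum of finitely many analytic functions. Its derivative can therefore jump only upwards, and the integral of \eqref{eq_second} over a period is non-positive. The first sum in \eqref{eq_second} is at most $\|\partial^2G_K\|_1$ in absolute value. Hence
$$
2\int_{\T^d}\sum_{\substack{i\le j<l\\ g_i\ne g_l}}\frac{|\langle u_l,(\partial G_K)u_i\rangle|^2}{g_i-g_l}\,d\theta\le Ka_K .
$$
Add these inequalities over $j=1,\ldots,J-1$. All terms are non-negative, and each pair with $g_i>g_l>\kappa$ has $i<l\le J$, so it is counted at least once.
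\end{proof}

Let $\phi$ be either the constant $1$, in which case we put $\kappa=-\infty$, or a function in $C_0^\infty((\kappa,\infty))$ with $0\le\phi\le1$. For $0<\nu\le\infty$, define
$$
I(\nu)=\int\phi(g)\phi(g')\exp\Big(-\frac{(g-g')^2}{2\nu^2}\Big)d\mu,\qquad D_K=\int_{\{g=g'\}}\phi(g)^2\,d\mu_K .
$$
\begin{prop}
\label{prop_step}
Under the assumptions of Lemma $\ref{lem_sum_rule}$,
\begin{equation}
\label{eq_step}
|I(\nu)-D_K|\le C_\phi(1+\nu^{-1})\,b_K+\nu(J-1)\,a_K .
\end{equation}
If $J=1$, the last term is absent, also for $\nu=\infty$.
\end{prop}
\begin{proof}
The Gaussian factor is the expectation of $e^{i\xi(g-g')/\nu}$, where $\xi$ is a standard normal variable. Thus the integrand in $I(\nu)$ has the form $\int e^{i(yg+y'g')}d\varrho(y,y')$ with
$$
\int(1+|y|+|y'|)\,d|\varrho|\le C_\phi(1+\nu^{-1}).
$$
By Lemma \ref{lem_truncation}, replacing $\mu$ by $\mu_K$ costs the first term in \eqref{eq_step}. The diagonal $g=g'$ then contributes $D_K$. Off the diagonal, the Gaussian factor is at most $\nu/|g-g'|$, and Lemma \ref{lem_sum_rule} applies. If $J=1$, the measure $\phi(g)\phi(g')\,d\mu_K$ is concentrated on the diagonal.
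\end{proof}

\begin{rem}
\label{rem_mechanism}
One can think of $I(\nu)$ as the part of the squared velocity that survives until time $1/\nu$, and of $D_K$ as the Drude weight of the truncation. The first error in \eqref{eq_step} is small if the wave does not notice the truncation by that time. The second is small if avoided crossings are not yet resolved. Both conditions can be met when few eigenvalues are involved, as is the case near an extended ground state. Using the same $K$ for $\nu$ and $\nu/2$, we then pass from one time scale to the next without ever computing $D_K$.
\end{rem}

\section{Almost ballistic transport}
We return to the setting of Section 3.4. Throughout this section,
$$
\delta:=\frac{s-d+1}4>0 .
$$
\subsection{Truncations of the heat semigroup}
We will apply Section 4 to $F(E)=e^{-tE}$, that is, to $G=P_t$. By \eqref{eq_gauss} and \eqref{eq_dual}, for $a=0,1,2$, $r\ge0$ and $u\in L^2(\T)$,
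\begin{equation}
\label{eq_dual_heat}
\|\partial^a\widehat P_r(\theta)\|\le C(1+r)^{a/2},\qquad\int_{\T^d}\|\partial^a\widehat P_r(\theta)u\|^2d\theta\le C(1+r)^{a-d/2}\|u\|^2 .
\end{equation}

\begin{lem}
\label{lem_three}
Let $G=P_t$ with $t\ge1$, and put $K_*=(\gamma\sqrt t/3)^s$. For all $K\ge1$:
\begin{enumerate}
\item $b_K\le Ct^{1/2}K^{-1}\log2K$;
\item $a_K\le Ct^{1-d/2}$;
\item for every $\theta$, at most $1+(K-1)/K_*$ eigenvalues of $G_K(\theta)$ exceed $1/4$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Duhamel's formula,
$$
[\Pi,\widehat P_t]=-\la\int_0^t\widehat P_r\,[\Pi,f]\,\widehat P_{t-r}\,dr .
$$
The operator $[\Pi,f]$ does not depend on $\theta$. Take its singular value decomposition, and apply the Cauchy--Schwarz inequality in $\theta$ and \eqref{eq_dual_heat} to each rank one term. Since $d\ge3$, Lemma \ref{lem_hankel} gives
$$
\int_{\T^d}\|[\Pi,\widehat P_t]\|_1\,d\theta\le C\log2K\int_0^tr^{-3/4}(t-r)^{-3/4}dr\le Ct^{-1/2}\log2K .
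$$
Differentiating the same formula in $\theta_1$ costs a factor $Ct^{1/2}$, so that $\int\|[\Pi,\partial\widehat P_t]\|_1d\theta\le C\log2K$. It remains to substitute these bounds and $v\le Ct^{1/2}$ into \eqref{eq_bk}.

(2) Apply the Leibniz rule to $\widehat P_t=\widehat P_{t/2}\widehat P_{t/2}$. For $a=0,1,2$ we have
$$
\|\Pi(\partial^a\widehat P_{t/2})(\partial^{2-a}\widehat P_{t/2})\Pi\|_1\le\|(\partial^a\widehat P_{t/2})\Pi\|_{\HS}\,\|(\partial^{2-a}\widehat P_{t/2})\Pi\|_{\HS},
$$
and $\int\|(\partial^a\widehat P_{t/2})\Pi\|_{\HS}^2\,d\theta\le CKt^{a-d/2}$ by \eqref{eq_dual_heat}.

(3) Equation \eqref{eq_ground} implies, for $u\in L^2(\T)$,
$$
\langle hu,\widehat H(\theta)hu\rangle=\sum_{j=1}^d\int_{\T}h(x)h(x+\omega_j)\big|e^{2\pi i\theta_j}u(x+\omega_j)-u(x)\big|^2dx\ge\Big(\frac9{10}\Big)^2\langle u,\widehat H_0(\theta)u\rangle .
$$
Thus $h(1+t\widehat H)h\ge(9/10)^2(1+t\widehat H_0)$, and therefore
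$$
\widehat P_t\le(1+t\widehat H)^{-1}\le(10/9)^2\,h(1+t\widehat H_0)^{-1}h .
$$
Suppose that $u$ is a linear combination of those $\chi_k$ for which $tW(\theta+k\omega)\ge24$. Then
$$
\langle u,\widehat P_tu\rangle^{1/2}\le\frac{10}9\Big(\|(1+t\widehat H_0)^{-1/2}u\|+\|(h-1)u\|\Big)\le\frac{10}9\Big(\frac15+\frac1{10}\Big)\|u\|=\frac{\|u\|}3 .
$$
By the min-max principle, the number of eigenvalues of $G_K(\theta)$ above $1/4$ is at most the number of $k\in[0,K)$ with $tW(\theta+k\omega)<24$. Any two such integers $k\ne k'$ satisfy $\dist((k-k')\omega,\Z^d)<3/\sqrt t$. By \eqref{eq_dio}, they are more than $K_*$ apart.
\end{proof}

\subsection{Summation over the scales}
The following is the central estimate of the paper. By \eqref{eq_heat_upper} and Lemma \ref{lem_heat_lower}, the natural scale for the $\cm$-measure of $[0,1/t]^2$ is $t^{-1-d/2}$. We show that only a small fraction of this amount lies outside an extremely thin neighborhood of the diagonal.

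\begin{thm}
\label{th_conductivity}
For all $t\ge C$ and $0<\nu\le1/t$,
$$
\cm\big\{(E,E')\in[0,1/t]^2\colon|E-E'|\ge\nu\big\}\le Ct^{-1-d/2-\delta}\log^2(1/\nu).
$$
\end{thm}
\begin{proof}
Let $G=P_t$ and $\kappa=1/4$. Fix $\phi\in C_0^\infty((1/4,\infty))$ with $0\le\phi\le1$ and $\phi=1$ on $[1/e,1]$. Take $t$ so large that $t\ge e$ and $K_*\ge1$, and put
$$
K_j=2^j\lceil K_*\rceil,\qquad\nu_j=2^{-j}t^{-\delta},\qquad j=0,1,\ldots
$$
We apply Proposition \ref{prop_step} with $K=K_j$ and $J=\lfloor1+(K_j-1)/K_*\rfloor$, at the values $\nu_j$ and $\nu_{j+1}$. Note that $J-1\le2^{j+1}$ and $s/2=(d-1)/2+2\delta$. By Lemma \ref{lem_three},
\begin{align*}
|I(\nu_j)-D_{K_j}|+|I(\nu_{j+1})-D_{K_j}|&\le Ct^{\delta+1/2-s/2}(j+\log t)+Ct^{-\delta}t^{1-d/2}\\
&\le Ct^{1-d/2-\delta}(j+\log t).
\end{align*}
For $j=0$ we have $J=1$, so the same bound holds for $|I(\infty)-D_{K_0}|$. Adding these inequalities, we get, for all $n\ge1$,
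\begin{equation}
\label{eq_telescope}
I(\infty)-I(\nu_n)\le Ct^{1-d/2-\delta}(n+\log t)^2 .
\end{equation}

Take $n=\lceil\log_2(1/\nu)\rceil$, so that $\nu_n\le\nu$ and $n+\log t\le C\log(1/\nu)$. The left hand side of \eqref{eq_telescope} is the integral against $\cm$ of the non-negative function
$$
|F^{[1]}(E,E')|^2\,\phi(g)\phi(g')\Big(1-\exp\Big(-\frac{(g-g')^2}{2\nu_n^2}\Big)\Big),\qquad g=e^{-tE},\quad g'=e^{-tE'}.
$$
On the set under consideration, $g,g'\in[1/e,1]$ and $|F^{[1]}|\ge t/e\ge1$, whence $|g-g'|\ge\nu_n$. The function is therefore at least $ct^2$ on that set, and the claim follows.
\end{proof}

\subsection{An almost conserved velocity}
Given a large time $T$, define
\begin{equation}
\label{eq_parameters}
t=(\log T)^{(d+6)/\delta},\qquad r=t\log^2T,\qquad Z=[X,P_r],\qquad Z(y)=e^{iyH}Ze^{-iyH}.
\end{equation}
Up to a constant factor, $Z$ is the velocity smoothly restricted to energies of order $1/r$. Note that $Ze_{\bze}=XP_re_{\bze}$.

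\begin{prop}
\label{prop_conserved}
For all sufficiently large $T$ and all $|y|\le T$,
$$
\|Z(y)-Z\|_\tau^2\le Cr^{1-d/2}(\log T)^{-2}.
$$
\end{prop}
\begin{proof}
Now let $F(E)=e^{-rE}$ and $d\varpi=|F^{[1]}|^2d\cm$. By \eqref{eq_calculus},
$$
\|Z(y)-Z\|_\tau^2=\int|e^{iy(E-E')}-1|^2\,d\varpi .
$$
The measure $\varpi$ is supported in $[0,\infty)^2$, and its total mass is $\|Z\|_\tau^2\le Cr^{1-d/2}$ by \eqref{eq_heat_upper}. We cover $[0,\infty)^2$ by three regions.

The region $|E-E'|<T^{-2}$ contributes at most $CT^{-2}r^{1-d/2}$.

In the region where $E,E'\le1/t$ and $|E-E'|\ge T^{-2}$, we use $|F^{[1]}|\le r$ and Theorem \ref{th_conductivity}. The contribution is at most
$$
Cr^2t^{-1-d/2-\delta}\log^2T=Cr^{1-d/2}(r/t)^{1+d/2}\,t^{-\delta}\log^2T=Cr^{1-d/2}(\log T)^{-2}.
$$

Finally, the region $\max\{E,E'\}>1/t$ contributes at most
$$
4t\int(E+E')\,d\varpi=8t\,\tau(Z^*HZ)=8t\int_{\T}\langle Xu,HXu\rangle\,dx,\qquad u:=P_re_{\bze}.
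$$
We have
$$
\langle Xu,HXu\rangle=\mathrm{Re}\,\langle X^2u,Hu\rangle-\tfrac12\langle u,[X,[X,H]]u\rangle .
$$
Here $\|[X,[X,H]]\|\le2$, and $\|Hu\|\le\|HP_{r/2}\|\,\|P_{r/2}e_{\bze}\|\le Cr^{-1-d/4}$. Together with \eqref{eq_heat_upper}, this gives $\langle Xu,HXu\rangle\le Cr^{-d/2}$. The contribution of the last region is thus at most $Ctr^{-d/2}=Cr^{1-d/2}(\log T)^{-2}$.
\end{proof}

\subsection{The main result}
\begin{proof}[Proof of Theorem $\ref{th_metal}(2)$]
Let $r=r_j$ and $Z=Z_j$ be given by \eqref{eq_parameters} for the time $2^j$. By Proposition \ref{prop_conserved} and Markov's inequality, the set of $x$ for which
\begin{equation}
\label{eq_good}
2^{-j}\int_0^{2^j}\|(Z(y)-Z)e_{\bze}\|^2dy\le j^{-1/2}r^{1-d/2}
\end{equation}
fails has measure at most $Cj^{-3/2}$. Hence, for almost every $x$, inequality \eqref{eq_good} holds for all large $j$. Fix such an $x$, for which \eqref{eq_heat_upper} and Lemma \ref{lem_heat_lower} also hold, and let $2^{j-1}\le T\le2^j$ with $j$ large. Since $\|Ze_{\bze}\|\ge cr^{1/2-d/4}$, we obtain from \eqref{eq_good}
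\begin{equation}
\label{eq_lower}
\Big\|\int_0^TZ(y)e_{\bze}\,dy\Big\|\ge T\|Ze_{\bze}\|-\sqrt2\,Tj^{-1/4}r^{1/2-d/4}\ge cTr^{1/2-d/4}.
\end{equation}

Next we relate this vector to the displacement. Let $X(T)=e^{iTH}Xe^{-iTH}$. We have
$$
Z=-i\int_0^rP_uBP_{r-u}\,du,\qquad\int_0^Te^{iyH}Be^{-iyH}dy=X(T)-X,
$$
and therefore
$$
\int_0^TZ(y)\,dy=-i\int_0^rP_u\big(X(T)-X\big)P_{r-u}\,du .
$$
The operators $P_u$ are contractions commuting with $e^{-iTH}$. By \eqref{eq_heat_upper}, for $0\le u\le r$,
$$
\|(X(T)-X)P_ue_{\bze}\|\le\|XP_ue^{-iTH}e_{\bze}\|+\|XP_ue_{\bze}\|\le\|Xe^{-iTH}e_{\bze}\|+C\sqrt r .
$$
Comparing with \eqref{eq_lower}, we conclude that, for all large $T$,
\begin{equation}
\label{eq_second_moment}
\|Xe^{-iTH}e_{\bze}\|\ge cTr^{-(d+2)/4}-C\sqrt r\ge cT(\log T)^{-A_0},\qquad A_0:=\frac{d+2}4\Big(2+\frac{d+6}\delta\Big).
\end{equation}

It remains to pass from the second moment to probabilities. Consider the random variable $n_1^2$ with respect to the distribution $|\langle e_{\bn},e^{-iTH}e_{\bze}\rangle|^2$. Its mean is at least $cT^2(\log T)^{-2A_0}$ by \eqref{eq_second_moment}, and its second moment is at most $CT^4$ by \eqref{eq_upper}. By the Paley--Zygmund inequality, $|n_1|\ge cT(\log T)^{-A_0}$ with probability at least $c(\log T)^{-4A_0}$. This proves \eqref{eq_main} with $A=4A_0+1$. For large $T$, the extra logarithm absorbs both the constants and the rescaling of time made in Section 3.1.
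\end{proof}
The proofs of Theorems \ref{th_metal} and \ref{th_transition} are now complete.

\section{Arbitrary frequencies and low dimensions}
\subsection{Ballistic motion for exponentially long times}
Applied to $H$ itself, the sum rule needs neither a ground state nor an arithmetic condition.
\begin{thm}
\label{th_long}
There is an absolute constant $c>0$ with the following property. For every $d\ge1$, every $\omega\in\R^d$, and every $f$ with $0<\Var f\le c\ep$, the operator \eqref{eq_h} satisfies
$$
\int_{\T}M_2(x,T)\,dx\ge\frac{(\ep T)^2}2\qquad\text{for}\qquad0\le\ep T\le\exp\big\{c(\ep/\Var f)^{1/3}\big\}.
$$
\end{thm}
\begin{proof}
We use the normalization \eqref{eq_normalized} and apply Proposition \ref{prop_step} with $G=H$, $\phi\equiv1$ and $J=K$. In this case $\mu=\cm$, $v\le2$, $a_K\le2$, and $[\Pi,\partial\widehat H]=0$. By Lemma \ref{lem_hankel}, $b_K\le C\la K^{-1}\log2K$. All constants in this proof are absolute.

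Let $1\le n\le1/\la$, $K_j=2^j$ and $\nu_j=2^{-j}\sqrt{\la n}$. For $0\le j<n$, Proposition \ref{prop_step} bounds both $|I(\nu_j)-D_{K_j}|$ and $|I(\nu_{j+1})-D_{K_j}|$ by $C\sqrt{\la n}$. The same bound holds for $|I(\infty)-D_1|$. Since $\nu_n\le2^{-n}$, we obtain
$$
\cm\{|E-E'|\ge2^{-n}\}\le C\big(I(\infty)-I(\nu_n)\big)\le C\la^{1/2}n^{3/2}.
$$
Take $n=\lfloor c_1\la^{-1/3}\rfloor$ with a small constant $c_1$, so that the right hand side is at most $1$; for small $\la$ we have $1\le n\le1/\la$. The total mass of $\cm$ is $2$, and hence $\cm\{|E-E'|<2^{-n}\}\ge1$. For $0\le T\le2^n$, formula \eqref{eq_calculus} now gives
$$
\int_{\T}\|Xe^{-iTH(x)}e_{\bze}\|^2dx=\|[X,e^{-iTH}]\|_\tau^2=\int\frac{4\sin^2(T(E-E')/2)}{(E-E')^2}\,d\cm\ge\frac{T^2}2 .\qedhere
$$
\end{proof}

\subsection{Absence of extended ground states for $d\le2$}
\begin{prop}
\label{prop_lowdim}
Let $d\le2$, and let $1,\omega_1,\ldots,\omega_d$ be rationally independent. Suppose that $f$ is continuous on $[0,1)$ and has a finite limit $f(1-0)\ne f(0)$. Then, for any $\la>0$ and $E_0\in\R$, equation \eqref{eq_ground} has no positive solution $h$ with $h,1/h\in L^\infty(\T)$.
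\end{prop}
\begin{proof}
Suppose that $h$ is such a solution, and let $x$ tend to $0$ from the right and from the left through phases at which $h(x+\bn\cdot\omega)$ solves the lattice equation and obeys the essential bounds of $h$. A diagonal argument produces positive sequences $h^\pm$ on $\Z^d$, bounded above and away from zero, with $H^\pm h^\pm=E_0h^\pm$. Here $H^\pm$ are the one-sided limits of $H(x)$ at $x=0$. Since $\bn\cdot\omega\notin\Z$ for $\bn\ne\bze$, we have
$$
H^--H^+=a\langle e_{\bze},\cdot\rangle e_{\bze},\qquad a=\la\big(f(1-0)-f(0)\big)\ne0 .
$$
By \eqref{eq_transform}, the ratio $w=h^-/h^+$ satisfies $L_{h^+}w=aw_{\bze}e_{\bze}$. Thus $w$ is a bounded subharmonic or superharmonic function for a random walk on $\Z^d$ whose conductances are bounded above and away from zero. For $d\le2$ this walk is recurrent, so $w$ is constant. This contradicts $aw_{\bze}\ne0$.
\end{proof}

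\begin{thebibliography}{99}
\bibitem{BES} J.~Bellissard, A.~van Elst, H.~Schulz-Baldes, \emph{The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. 35 (1994).
\bibitem{BLS} J.~Bellissard, R.~Lima, E.~Scoppola, \emph{Localization in $\nu$-dimensional incommensurate structures}, Comm. Math. Phys. 88 (1983).
\bibitem{Bourgain} J.~Bourgain, \emph{On the spectrum of lattice Schr\"odinger operators with deterministic potential (II)}, J. Anal. Math. 88 (2002).
\bibitem{CSZ} H.~Cao, Y.~Shi, Z.~Zhang, \emph{Localization for Lipschitz monotone quasi-periodic Schr\"odinger operators on $\Z^d$ via Rellich functions analysis}, Comm. Math. Phys. (2025).
\bibitem{Delmotte} T.~Delmotte, \emph{Parabolic Harnack inequality and estimates of Markov chains on graphs}, Rev. Mat. Iberoamericana 15 (1999), 181--232.
\bibitem{DGS} M.~Duerinckx, A.~Gloria, C.~Shirley, \emph{Approximate normal forms via Floquet--Bloch theory: Nehoro\v{s}ev stability for linear waves in quasiperiodic media}, Comm. Math. Phys. 383 (2021).
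\bibitem{FP} A.~Figotin, L.~Pastur, \emph{An exactly solvable model of a multidimensional incommensurate structure}, Comm. Math. Phys. 95 (1984).
\bibitem{GK} F.~Germinet, A.~Klein, \emph{A characterization of the Anderson metal-insulator transport transition}, Duke Math. J. 124 (2004).
\bibitem{GJLS} A.~Gordon, S.~Jitomirskaya, Y.~Last, B.~Simon, \emph{Duality and singular continuous spectrum in the almost Mathieu equation}, Acta Math. 178 (1997).
\bibitem{GFP} D.~Grempel, S.~Fishman, R.~Prange, \emph{Localization in an incommensurate potential: an exactly solvable model}, Phys. Rev. Lett. 49 (1982).
\bibitem{JK1} S.~Jitomirskaya, I.~Kachkovskiy, \emph{All couplings localization for quasiperiodic operators with monotone potentials}, J. Eur. Math. Soc. 21 (2019).
\bibitem{JK2} S.~Jitomirskaya, I.~Kachkovskiy, \emph{Sharp arithmetic localization for quasiperiodic operators with monotone potentials}, arXiv:2407.00703.
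\bibitem{JS} S.~Jitomirskaya, T.~Stoiber, \emph{Large gaps and the ten martini problem for monotone quasiperiodic Schr\"odinger operators}, arXiv:2611.21544.
\bibitem{Kach} I.~Kachkovskiy, \emph{Localization for quasiperiodic operators with unbounded monotone potentials}, J. Funct. Anal. 277 (2019).
\bibitem{KPS1} I.~Kachkovskiy, L.~Parnovski, R.~Shterenberg, \emph{Convergence of perturbation series for unbounded monotone quasiperiodic operators}, Adv. Math. 409 (2022); arXiv:2006.00346.
\bibitem{KPS2} I.~Kachkovskiy, L.~Parnovski, R.~Shterenberg, \emph{Perturbative diagonalization and spectral gaps of quasiperiodic operators on $\ell^2(\Z^d)$ with monotone potentials}, Comm. Math. Phys. (2025); arXiv:2408.05650.
\bibitem{KPS3} I.~Kachkovskiy, L.~Parnovski, R.~Shterenberg, \emph{Smooth perturbation theory and generic Cantor spectrum for multi-dimensional monotone quasiperiodic operators}, arXiv:2610.00733.
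\bibitem{KLSS} Yu.~Karpeshina, Y.-R.~Lee, R.~Shterenberg, G.~Stolz, \emph{Ballistic transport for the Schr\"odinger operator with limit-periodic or quasi-periodic potential in dimension two}, arXiv:1507.06523.
\bibitem{KaPS} Yu.~Karpeshina, L.~Parnovski, R.~Shterenberg, \emph{Ballistic transport for Schr\"odinger operators with quasi-periodic potentials}, arXiv:2102.03677.
\bibitem{Kato} T.~Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1995.
\bibitem{Kohn} W.~Kohn, \emph{Theory of the insulating state}, Phys. Rev. 133 (1964).
\bibitem{Kozlov} S.~M.~Kozlov, \emph{Reducibility of quasiperiodic differential operators and averaging}, Trudy Moskov. Mat. Obshch. 46 (1983).
\bibitem{KN} L.~Kuipers, H.~Niederreiter, \emph{Uniform Distribution of Sequences}, Wiley, 1974.
\bibitem{Levitov} L.~S.~Levitov, \emph{Delocalization of vibrational modes caused by electric dipole interaction}, Phys. Rev. Lett. 64 (1990).
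\bibitem{OAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026), github.com/openai/math.
\bibitem{Simon} B.~Simon, \emph{Almost periodic Schr\"odinger operators IV. The Maryland model}, Ann. Physics 159 (1985).
\end{thebibliography}
\end{document}
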